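\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\n}[1]{\lVert #1\rVert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Hele-Shaw flow with zero contact angle]{Well-posedness and self-similar spreading for the Hele-Shaw flow with zero contact angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

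\begin{abstract}
Consider a droplet in a Hele-Shaw cell that is driven by surface tension and meets a flat wall at zero contact angle. The fluid domain then has two moving cusps. Well-posedness with moving contact points is known for small positive angles. For zero angle, the rigorous derivation of the thin-film equation by Giacomelli and Otto presupposes that smooth solutions exist.

\medskip

We prove local existence, uniqueness, and smoothness up to the contact points for all sufficiently regular graph-like droplets with non-degenerate cusps, without a smallness condition. For aspect ratio $\eps$, the solutions converge to the classical solution of the thin-film equation at the optimal rate $\eps^2$ for as long as the latter exists. Thin droplets close to the Smyth--Hill profile exist for all times and approach it at the sharp rate $t^{-4/5}$, with an explicit leading correction. The dissipation consists of two parts that scale differently at the contact points. The proof rests on their joint coercivity in weighted inner products after commutation with derivatives.
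\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of results}

\subsection{The Hele-Shaw flow formulated as a free boundary problem}
Consider a viscous droplet that rests on the wall $\{z=0\}$ of a Hele-Shaw cell and fills the region
\[
\Omega(t)=\{(y,z):\ Y_-(t)<y<Y_+(t),\ 0<z<h(t,y)\}.
\]
With $\kappa:=h_{yy}(1+\eps^2h_y^2)^{-3/2}$, its velocity $U$ and pressure $p$ solve
\begin{subequations}\label{hs}
\begin{align}
U_1=-p_y,\quad \eps^2U_2=-p_z,\quad \p_yU_1+\p_zU_2&=0 &&\text{in }\Omega(t),\label{hs1}\\
U_2&=0&&\text{at }z=0,\label{hs2}\\
p=-\kappa,\quad h_t+h_yU_1&=U_2&&\text{at }z=h,\label{hs3}\\
h=h_y=0,\quad \tfrac{\dd}{\dd t}Y_\pm&=U_1&&\text{at }y=Y_\pm.\label{hs4}
\end{align}
\end{subequations}
For $\eps=1$ this is Darcy's law with surface tension. For $0<\eps<1$ it is the same flow, written for a droplet of height $\eps h$ at physical time $t/\eps$. The condition $h_y=0$ in \eqref{hs4} expresses \emph{complete wetting}: the droplet has no equilibrium shape and is expected to spread forever. The mass $\int h\,\dd y$ is conserved. Since \eqref{hs} is invariant under $(t,y,z,h)\mapsto(\lambda^3t,\lambda y,\lambda z,\lambda h)$, we may normalize the mass to $\frac{16}{15}$.

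\subsection{The thin-film limit and its special solution}
For $\eps=0$ we get $U_1=h_{yyy}$, and \eqref{hs} becomes the thin-film equation $h_t+(hh_{yyy})_y=0$ with zero contact angle. It has the self-similar solution of Smyth and Hill \cite{SH},
\begin{equation}\label{sh}
h=L^{-1}H(y/L),\qquad L:=(1+120t)^{1/5},\qquad H(x):=(1-x^2)_+^2 .
\end{equation}
For $\eps>0$ this is not a solution. Its physical aspect ratio $\eps L^{-2}$ decays, however, so one expects \eqref{sh} to describe the late stage of spreading in the full model as well. In this paper we construct solutions to \eqref{hs} and confirm this expectation for thin droplets near \eqref{sh}.

\subsection{Transformation onto a fixed domain}\label{sec:trafo}
Let $\psi:=\int_0^zU_1\,\dd z'$, so that $U=(\psi_z,-\psi_y)$. After eliminating $p$, which is recovered by integration, \eqref{hs1}--\eqref{hs3} read
\begin{equation}\label{stream}
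\psi_{zz}+\eps^2\psi_{yy}=0,\qquad (\psi_z-\eps^2h_y\psi_y)_{|z=h}=\kappa_y,\qquad h_t+\p_y(\psi_{|z=h})=0 .
\end{equation}
Put $I:=(-1,1)$, $Q:=I\times(0,1)$, and $\rho:=1-x^2$, so that $H=\rho^2$ on $I$. We define the mass-Lagrangian map $Y(t,x)$ and a function $\phi(t,x,\eta)$, $(x,\eta)\in Q$, by
\begin{equation}\label{lag}
\int_{Y_-(t)}^{Y(t,x)}h\,\dd y=\int_{-1}^xH\,\dd x',\qquad \psi(t,Y,\eta h)=h\,\phi(t,x,\eta).
\end{equation}
With $J:=1/Y_x$ we have $h=HJ$. We abbreviate
\begin{equation}\label{coef}
A:=HJ^2,\qquad \theta:=h_y=H'J^2-HJ^3Y_{xx},\qquad a:=J^5(1+\eps^2\theta^2)^{-3/2}.
\end{equation}
Then $h\p_z=\p_\eta$ and $h\p_y=A\p_x-\theta\eta\p_\eta$. Hence $U_1=\phi_\eta$ and $U_2=-V\phi$, where
\[
V\phi:=A\phi_x+\theta(\phi-\eta\phi_\eta).
\]
Set $\KK_\eps(Y):=\kappa_y=J\p_x\kappa$ and $\TT g:=-\theta\eta g-\int_\eta^1(Ag_x+\theta g)\,\dd\eta'$. For bounded $U$, problem \eqref{stream} is equivalent to
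\begin{subequations}\label{main}
\begin{align}
\phi_\eta+\eps^2\TT V\phi&=\KK_\eps(Y)\quad\text{in }Q,\qquad \phi_{|\eta=0}=0,\label{ell}\\
Y_t&=\phi_{|\eta=1}.\label{kin}
\end{align}
\end{subequations}
Indeed, the $\eta$-derivative of \eqref{ell} is the first equation in \eqref{stream}, and its value at $\eta=1$ is the second. By \eqref{lag} we have $h_t+(hY_t)_y=0$. The third equation thus says that $h(Y_t-\phi_{|\eta=1})$ is constant in $y$, and the constant is zero because $h$ vanishes at $Y_\pm$.

If $Y$ and $\phi$ are smooth up to $x=\pm1$ and $Y_x>0$, then \eqref{hs4} holds automatically. This is because $A=\theta=0$ at $x=\pm1$, so that $Y_t=\phi_\eta=h_{yyy}$ there.

Since $(HA)_x=2H\theta$, we have for $\chi_{|\eta=0}=0$
\begin{equation}\label{adj}
\int_QHg\,V\chi=-\int_QH\big((Ag_x+\theta g)\chi+\theta g\,\eta\chi_\eta\big)=\int_QH(\TT g)\chi_\eta .
\end{equation}
The weak form of \eqref{ell} is therefore $B_0(\phi,\chi)=\int_IH\KK_\eps(Y)\chi_{|\eta=1}$, where
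\begin{equation}\label{Bk}
B_k(\phi,\chi):=\int_Q\rho^{k+2}\big(\phi_\eta\chi_\eta+\eps^2\,V\phi\,V\chi\big).
\end{equation}
The quantity $B_0(\phi,\phi)$ is the dissipation, and its two summands scale differently as $\rho\searrow0$. For wavelengths above $\eps\rho^2$ the first dominates, and the evolution is degenerate parabolic of fourth order. For shorter wavelengths the second dominates, and the evolution is nonlocal of third order. Neither summand is a perturbation of the other, however small $\eps>0$ is.

\subsection{Comparison to works on contact points and on the thin-film equation}
Without contact points, the Hele-Shaw flow with surface tension is treated in \cite{DR,CP,ES}, and its thin-film limit in \cite{MP}. Bazaliy and Friedman \cite{BF} solve the problem with contact points that do not move. Kn\"upfer and Masmoudi \cite{KM1,KM2} prove well-posedness with moving contact points and justify the lubrication approximation. Their contact angle is small and positive, and their analysis is built on the Mellin transform in a wedge. The a-priori estimates of Bocchi, Castro, and Gancedo \cite{BCG} concern angles in $(0,\pi)$. The recent work \cite{GKLMS} on the Stokes flow is also set in a wedge.

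The closest work for zero contact angle is by Giacomelli and Otto \cite{GO}. Assuming that smooth solutions of the Darcy flow exist, they prove convergence to a weak solution of the thin-film equation, without a rate. To our knowledge, neither existence nor uniqueness of classical solutions to \eqref{hs} has been proved for $\eps>0$.

For $\eps=0$ much more is known. Classical solutions are constructed in \cite{GKO,GK}. The linearization at \eqref{sh} is diagonalized in \cite{BW}, and convergence to \eqref{sh} is proved in \cite{CT,G,Se}. The case $\eps=0$ of our results is included only for comparison.

Our guiding idea comes from Gnann, Ibrahim, and Masmoudi \cite{GIM}, who study receding waves of the thin-film equation. Their linear operator is also a sum of two parts with different scaling. They keep both parts, commute the equation with first-order operators, and find weighted inner products in which the commuted parts are coercive simultaneously. We apply this strategy to the two parts of \eqref{Bk}. The operators that we commute with are the plain derivatives $\p_x^k$, which were used for $\eps=0$ in \cite{GKO}. The coordinates $Y$ and the spaces $\HH^k$ below are taken from \cite{G,GI}. In place of the contraction argument of \cite{GIM} we use a polynomial Galerkin scheme, which is compatible with all commutations at once.

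\subsection{Outline and statement of results}
In \S\ref{sec:lin} we prove coercivity of the commuted forms and derive an elliptic and a parabolic estimate, both uniform in $\eps$. In \S\ref{sec:non} we state the nonlinear estimates, deduce the theorems from them, and finally prove these estimates. We use the norms
\begin{equation}\label{norms}
|f|_j^2:=\int_I\rho^{j+2}f^2\,\dd x,\qquad \n f_k^2:=\sum_{j=0}^k|\p_x^jf|_j^2 .
\end{equation}
Let $\HH^k$ be the completion of $C^\infty(\bar I)$ in $\n\cdot_k$. For $M\ge1$ put
\[
\OO_M:=\{Y\in\HH^{12}:\ \n Y_{12}\le M,\ Y_x\ge1/M\}.
\]
A solution of \eqref{hs} is called \emph{regular} on $[0,T)$ if
\begin{itemize}
\item $Y\in C^0([0,T);C^1(\bar I))\cap C^1((0,T);C^\infty(\bar I))$, and $Y$ maps each compact subinterval of $[0,T)$ into some $\OO_M$;
\item for each $t>0$, the velocity is bounded and is smooth on $\overline{\Omega(t)}$ away from the contact points.
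\end{itemize}

\begin{theorem}[Well-posedness]\label{th1}
Let $\eps\in[0,1]$ and $Y^{(0)}\in\OO_M$. Then \eqref{hs} has exactly one maximal regular solution with $Y_{|t=0}=Y^{(0)}$, defined on an interval $[0,T_*)$. For $t>0$ we have $\phi(t)\in C^\infty(\bar Q)$. Moreover:
\begin{enumerate}[(a)]
\item There are $T_0\in(0,1]$ and $M'$, depending only on $M$, such that $T_*>T_0$ and
\[
Y(t)\in\OO_{M'},\qquad\n{Y(t)}_k\lesssim_{k,M}\min\{\n{Y^{(0)}}_k,\,t^{-k/2}\}\qquad\text{for }0<t\le T_0,\ k\ge12 .
\]
\item If $T_*<\infty$, then $\n{Y(t)}_{12}+(\min_xY_x(t))^{-1}\to\infty$ as $t\nearrow T_*$.
\item Two regular solutions that lie in $\OO_M$ for $t\in[0,T]$ satisfy $\n{(Y-\bar Y)(t)}_2\lesssim_{M,T}\n{(Y-\bar Y)(0)}_2$ on $[0,T]$.
\end{enumerate}
\end{theorem}

The theorem applies to every initial profile $h\in C^{14}([Y_-,Y_+])$ that is positive inside and satisfies $h=h_y=0<h_{yy}$ at $Y_\pm$. Near $Y_-$, the cube roots of the two sides of the first equation in \eqref{lag} are then $C^{12}$-functions of $Y$ and $x$ with positive derivative, and likewise at $Y_+$. Hence $Y^{(0)}\in C^{12}(\bar I)$ and $Y^{(0)}_x>0$.

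\begin{theorem}[Lubrication approximation]\label{th2}
Let $Y^{(0)}\in C^\infty(\bar I)$ with $Y^{(0)}_x>0$ on $\bar I$, and suppose that the regular solution $\bar Y$ for $\eps=0$ exists on $[0,T]$. For sufficiently small $\eps>0$, the regular solution $Y$ with the same initial datum exists on $[0,T]$, and
\[
\sup_{0\le t\le T}\n{Y-\bar Y}_{C^m(\bar I)}\lesssim_{m,T,Y^{(0)}}\eps^2\qquad\text{for all }m\ge0 .
\]
In general, $\eps^2$ cannot be replaced by $o(\eps^2)$.
\end{theorem}

\begin{theorem}[Self-similar spreading]\label{th3}
There is $\delta>0$ such that $T_*=\infty$ whenever $\n{Y^{(0)}-x}_{13}+\eps\le\delta$. The center of mass $y_c=\frac{15}{16}\int_IHY\,\dd x$ is then constant, and with $L$ as in \eqref{sh},
\begin{equation}\label{stab}
\n{L^{-1}(Y-y_c)-x}_2\lesssim\big(\n{Y^{(0)}-x}_2+\eps^2\big)L^{-4}\qquad\text{for }t\ge0 .
\end{equation}
Furthermore, there is $c\in\mathbb R$ such that for all $m\ge0$ and $t\ge1$
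\begin{equation}\label{asym}
\big\lVert Y-y_c-Lx-\eps^2L^{-3}W-cL^{-4}x\big\rVert_{C^m(\bar I)}\lesssim_mL^{-7},
\end{equation}
where $W:=\frac{1}{308233}\big(-775898\,x-93654\,x^3+214458\,x^5-86986\,x^7\big)$.
\end{theorem}

In the original variables, $h=H/Y_x$ and \eqref{asym} give
\[
\sup_{y\in\mathbb R}|Lh(t,y_c+Ly)-H(y)|\lesssim t^{-4/5},\qquad
Y_\pm(t)=y_c\pm\big(L-\gamma\eps^2L^{-3}\big)+O(t^{-4/5}),
\]
with $\gamma=-W(1)=\frac{742080}{308233}\approx2.41$. The contact points thus lag behind the thin-film prediction by a universal amount. Since $W'(0)\neq0$, the rate $t^{-4/5}$ for the rescaled profile is sharp for every $\eps>0$, whereas it is $t^{-1}$ for $\eps=0$. The term with $c$ corresponds to a shift in time.

\begin{remark}
The results are two-dimensional and concern graphs with $h_{yy}>0$ at the contact points. Theorem~\ref{th3} is perturbative, and we make no claim on global existence for large data. The regularity index $12$ has not been optimized.
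\end{remark}

\subsection{Notation}
We write $f\lesssim_Pg$ or $f=O(g)$ if $f\le Cg$, or $|f|\le Cg$ respectively, with $C$ depending only on the parameters $P$. We write $f\sim g$ for a two-sided bound. Dependence on the order $k$ and on $M$ is usually suppressed. Constants never depend on $\eps\in[0,1]$ or on the Galerkin parameter $N$. A prime and $\p$ both denote $\p_x$. For functions on $Q$, the norms \eqref{norms} include an integration over $\eta\in(0,1)$. The polynomials in $x$ of degree at most $N$ form the space $\mathbb P_N$, and $\mathbb P_\infty:=C^\infty(\bar I)$.

\section{Linear theory}\label{sec:lin}

\subsection{Properties of the norms}
Let $P_n$, $n\ge0$, be the orthonormal polynomials for the weight $H$, and let $f_n:=\int_IHfP_n$. We put
\begin{equation}\label{Pj}
\PP_j:=-\rho^{-j-2}\p\rho^{j+3}\p=-\rho\p^2+(2j+6)x\p,\qquad\text{so that}\qquad\p\PP_j=(\PP_{j+1}+2j+6)\p .
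\end{equation}

\begin{lemma}\label{lem:norms}
For $f,g\in C^\infty(\bar I)$ the following holds.
\begin{enumerate}[(a)]
\item $\n f_k^2\sim\sum_n(1+n)^{2k}f_n^2\sim\n f_0^2+|\p^kf|_k^2$. In particular, the spaces $\HH^k$ satisfy the usual interpolation inequalities and embed compactly into one another. The truncation $\Pi_Nf:=\sum_{n\le N}f_nP_n$ is an orthogonal projection in every $\HH^k$.
\item $\n{f'}_k+\n{\rho f''}_k\lesssim\n f_{k+2}$, $\n{\rho f'}_k\lesssim\n f_{k+1}$, and $\sup|\p^jf|\lesssim\n f_{2j+4}$.
\item If $i+j\le k$, then $|\p^if\,\p^jg|_k$ and $\n{fg}_k$ are bounded by a constant times
\[
\min\big\{\n f_4\n g_k+\n f_k\n g_4,\ \n f_{k+4}\n g_k\big\}.
\]
Moreover, $\n{\rho f'g'}_k\lesssim\n f_5\n g_{k+1}+\n f_{k+1}\n g_5$.
\item Let $F$ be smooth near $\bar I\times K$, where $K\subset\mathbb R^m$ is compact and convex, and let $f$ take values in $K$. Then $\n{F(x,f)}_k\lesssim_{F,K}1+\n f_k$. The summand $1$ can be dropped if $0\in K$ and $F(x,0)=0$.
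\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\PP_0$ is symmetric for the weight $H$ and preserves degrees, so $\PP_0P_n=n(n+5)P_n$. By \eqref{Pj}, the $\p^jP_n$ are eigenfunctions of $\PP_j$. They are therefore orthogonal for the weight $\rho^{j+2}$, with $|\p^jP_n|_j^2=\prod_{i<j}(n-i)(n+i+5)$. This gives (a).

Hardy's inequality $|f|_j\lesssim|f'|_{j+2}+|f|_{j+2}$ yields the bound for $f'$. The bound for $\rho f''=6xf'-\PP_0f$ follows, and the bound for $\rho f'$ comes from Leibniz' rule.

For the remaining claims we use the classical identification of $f$ with the zonal function $f(\omega_7)$ on the sphere $S^6\subset\mathbb R^7$. The surface measure projects to a multiple of $H\,\dd x$, the Laplacian becomes $-\PP_0$, and $\nabla f\cdot\nabla g=\rho f'g'$. By (a), $\n\cdot_k$ is equivalent to the norm of $W^{k,2}(S^6)$. Sobolev's embedding $W^{j+4,2}(S^6)\subset C^j(S^6)$ gives $\sup|f|\lesssim\n f_4$, which completes (b).

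The complex vector field $Z:=(\omega_1+\mathrm i\omega_2)\p_{\omega_7}-\omega_7(\p_{\omega_1}+\mathrm i\p_{\omega_2})$ is tangent to $S^6$, and $Z^jf=(\omega_1+\mathrm i\omega_2)^j\p^jf$. Hence $|\p^if\,\p^jg|_{i+j}$ is a constant multiple of $\n{Z^if\,Z^jg}_{L^2(S^6)}$. Now (c) and (d) follow from Sobolev's embedding and the Moser estimates \cite[Ch.~13, \S3]{T}, applied in charts. These state that
\[
\n{\nabla^if\,\nabla^jg}_{L^2}\lesssim\n f_{L^\infty}\n g_{W^{i+j,2}}+\n f_{W^{i+j,2}}\n g_{L^\infty},
\]
and that $\n{F(f)}_{W^{k,2}}\le C(\n f_{L^\infty})\n f_{W^{k,2}}$ for smooth $F$ with $F(0)=0$.
\end{proof}

Let $Y\in\OO_M$ be smooth, and note that $\n Y_1\gtrsim1$. The coefficients $J,\theta,a$ in \eqref{coef} are smooth functions of $(x,\eps^2,Y',\rho Y'')$. Lemma~\ref{lem:norms} gives
\begin{equation}\label{coefb}
\begin{gathered}
\n{J^2}_k+\n\theta_k+\n a_k\lesssim\n Y_{k+2},\qquad \n{A''}_k+\n{\theta'}_k+\n{a'}_k\lesssim\n Y_{k+4},\\
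J\sim a\sim1,\qquad|J'|+|a'|+|a''|\lesssim1,\qquad|\theta|+|A'|\lesssim\rho .
\end{gathered}
\end{equation}
For $f\in\{A'',\theta',a'\}$ we thus have $\n f_8\lesssim1$. We apply Lemma~\ref{lem:norms}(c) at order $k-1$, with the second bound if $k\le5$ and the first bound otherwise, and obtain
\begin{equation}\label{comm}
|\p^if\,\p^jg|_k\lesssim\n g_{k-1}+\n Y_{k+3}\n g_{\min\{k-1,4\}}\qquad\text{for }i+j\le k-1 .
\end{equation}
After integration in $\eta$, this also holds for functions $g$ on $Q$.

\subsection{Coercivity of the commuted forms}
For $N\le\infty$, let $\VV_N$ consist of all $\chi$ on $Q$ such that $\chi_{|\eta=0}=0$, $\chi(\cdot,\eta)\in\mathbb P_N$, and $\n{\chi_\eta}_k<\infty$ for all $k$. We set
\[
|\chi|_{k,\eps}^2:=|\chi_\eta|_k^2+\eps^2|H\chi_x|_k^2,\qquad\n\chi_{k,\eps}^2:=\sum_{j=0}^k|\p^j\chi|_{j,\eps}^2 .
\]
Both $|\chi|_k$ and $|\chi_{|\eta=1}|_k$ are at most $|\chi_\eta|_k$. Hence $|V\chi-J^2H\chi_x|_k\lesssim|\chi_\eta|_k$, and
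\begin{equation}\label{coer0}
B_k(\chi,\chi)\sim|\chi|_{k,\eps}^2 .
\end{equation}
The operator $S_k\chi:=(-1)^k\rho^{-2}\p^k(\rho^{k+2}\chi)$ maps $\VV_{N-k}$ into $\VV_N$, and
\begin{equation}\label{Sk}
\int_IHg\,S_k\chi=\int_I\rho^{k+2}(\p^kg)\chi .
\end{equation}
Testing an equation with $S_k\chi$ therefore amounts to commuting it with $\p^k$.

\begin{lemma}\label{lem:coer}
Let $Y\in\OO_M$ be smooth, $\phi,\chi\in\VV_\infty$, and $\varphi:=\p^k\phi$. Put $r_0:=0$ and
\[
r_k:=\n\phi_{k-1,\eps}+\n Y_{k+3}\n\phi_{\min\{k-1,4\},\eps}\qquad\text{for }k\ge1 .
\]
Then there are $c,C>0$, depending only on $k$ and $M$, such that
\begin{equation}\label{coer}
|B_0(\phi,S_k\chi)|\le C(|\varphi|_{k,\eps}+r_k)|\chi|_{k,\eps},\qquad B_0(\phi,S_k\varphi)\ge c|\varphi|_{k,\eps}^2-Cr_k^2 .
\end{equation}
\end{lemma}

\begin{proof}
The case $k=0$ is \eqref{coer0}. Let $k\ge1$, $g:=\eps V\phi$, and $G:=\p^kg$. By Leibniz' rule and \eqref{comm},
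\begin{equation}\label{G}
G=\eps V\varphi+\eps kA'\varphi+e_1,\qquad|e_1|_k\lesssim r_k .
\end{equation}
The same formula at lower orders shows that $\n g_{k-1}\lesssim r_k$, and that $\n g_j\lesssim\n\phi_{j,\eps}$ for $j\le4$. Using \eqref{comm} again, we find
\[
\p^k(Ag_x)=AG_x+kA'G+e_2,\qquad\p^k(\theta g)=\theta G+e_3,\qquad|e_2|_k+|e_3|_k\lesssim r_k .
\]
We insert this into \eqref{adj}, use \eqref{Sk}, and integrate the term $AG_x$ by parts:
\begin{align*}
\int_QHg\,VS_k\chi&=-\int_Q\rho^{k+2}\big(\p^k(Ag_x+\theta g)\,\chi+\p^k(\theta g)\,\eta\chi_\eta\big)\\
&=\int_Q\rho^{k+2}G\,(V\chi+\beta\chi)+O(r_k|\chi_\eta|_k).
\end{align*}
Here $\beta:=\rho^{-k-2}(\rho^{k+2}A)'-kA'-2\theta$, so $|\beta|\lesssim\rho$ by \eqref{coefb}. Together with \eqref{G} this yields
\begin{equation}\label{Bcomm}
|B_0(\phi,S_k\chi)-B_k(\varphi,\chi)|\lesssim\eps|\rho\varphi|_k|\chi|_{k,\eps}+\eps|\varphi|_{k,\eps}|\rho\chi|_k+r_k|\chi|_{k,\eps},
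\end{equation}
and the first estimate follows.

The terms with $\rho\varphi$ and $\rho\chi$ in \eqref{Bcomm} contain $k$ derivatives of $\phi$ when $\chi=\varphi$. We control them by the first part of the dissipation near the contact points and by the second part away from them. For $\sigma>0$ we have $\rho^2\le\sigma^2+\sigma^{-1}\rho^3$, so that
\[
\eps^2|\rho\varphi|_k^2\le\sigma^2|\varphi_\eta|_k^2+\sigma^{-1}\eps^2|H\p\,\p^{k-1}\phi|_{k-1}^2\le\sigma^2|\varphi|_{k,\eps}^2+\sigma^{-1}r_k^2 .
\]
For small $\sigma$, the second estimate follows from \eqref{coer0}, \eqref{Bcomm}, and Young's inequality.
\end{proof}

\subsection{Elliptic regularity}
\begin{proposition}\label{prop:ell}
Let $Y\in\OO_M$ and $K$ be smooth on $\bar I$, and let $N\le\infty$. There is exactly one $\phi\in\VV_N$ with
\begin{equation}\label{weak}
B_0(\phi,\chi)=\int_IHK\chi_{|\eta=1}\qquad\text{for all }\chi\in\VV_N,
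\end{equation}
and it satisfies $\n\phi_{k,\eps}\lesssim\n K_k+\n Y_{k+3}\n K_4$ for all $k\ge0$. Furthermore:
\begin{enumerate}[(a)]
\item If $N=\infty$, then $\phi\in C^\infty(\bar Q)$ and $\phi_\eta+\eps^2\TT V\phi=K$. It is the only solution of this equation that is smooth on $I\times[0,1]$, vanishes at $\eta=0$, and has bounded $\phi_\eta$ and $V\phi$.
\item Let $(Y_j,K_j)\to(Y,K)$ in $C^\infty(\bar I)$ and $N_j\to\infty$, where $N_j=\infty$ is allowed. Then the traces at $\eta=1$ of the corresponding solutions converge in $C^\infty(\bar I)$ to that of the solution for $(Y,K)$ and $N=\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $N<\infty$, the space $\VV_N$ is complete in $|\cdot|_{0,\eps}$, so the Lax--Milgram lemma applies by \eqref{coer0}. The choice $\chi=S_k\p^k\phi\in\VV_N$ and \eqref{coer} give $|\p^k\phi|_{k,\eps}\lesssim\n K_k+r_k$. For $k\le4$ we have $r_k\lesssim\n\phi_{k-1,\eps}$, so $\n\phi_{k,\eps}\lesssim\n K_k$ by induction. The estimate for all $k$ follows by a second induction.

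As $N\to\infty$, a subsequence converges weakly to some $\phi\in\VV_\infty$. This limit obeys the same estimate and satisfies \eqref{weak} for all $\chi$ that are polynomial in $x$. By \eqref{adj} and density, $\phi_\eta+\eps^2\TT V\phi=K$, so \eqref{weak} holds on all of $\VV_\infty$. Written out, the equation is
\[
(1+\eps^2\theta^2\eta^2)\phi_\eta=K+\eps^2\theta\eta(A\phi_x+\theta\phi)+\eps^2\int_\eta^1(A\p_x+\theta)V\phi\,\dd\eta' .
\]
The right-hand side has one more $\eta$-derivative than $\phi_\eta$, and $\phi$ is smooth in $x$. By induction, $\phi\in C^\infty(\bar Q)$.

Let $\tilde\phi$ be the difference of two solutions in the class described in (a). Let $\xi_n:=\xi(n\rho)$, where $\xi\ge0$ is smooth, vanishes near $0$, and equals $1$ on $[1,\infty)$. Then $B_0(\tilde\phi,\xi_n\tilde\phi)=0$, and $|A\xi_n'|\lesssim1/n$. Letting $n\to\infty$ gives $\tilde\phi_\eta=0$, so $\tilde\phi=0$.

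In (b), the solutions are bounded in every norm $\n\cdot_{k,\eps}$, and each weak limit is the unique solution for $(Y,K)$. The traces converge strongly by the compactness in Lemma~\ref{lem:norms}(a).
\end{proof}

\subsection{Parabolic regularity}
For a positive coefficient $a$ we define
\[
E_k[w]:=\int_Ia\rho^{k+4}(\p^{k+2}w)^2,\qquad\ell_k(w,\chi):=-\int_Ia\rho^{k+4}\,\p^{k+2}w\;\p^2\chi_{|\eta=1}.
\]
If $a\sim1$, then $\n w_{k+2}^2\sim E_k[w]+\n w_0^2$ by Lemma~\ref{lem:norms}(a).

\begin{proposition}\label{prop:par}
Let $a=a(t,x)$ satisfy $a\ge C_0^{-1}$ and $|a|+|a_x|+|a_t|\le C_0$. Let $w$ be $C^1$ in time with values in $C^\infty(\bar I)$, and let $\p^kw\in\mathbb P_N$, where $N\le\infty$. Suppose that at some time there are $\varphi\in\VV_N$ and $g\ge0$ such that $\varphi_{|\eta=1}=\p^kw_t$ and, with $f:=\n w_{k+3}+g$,
\begin{subequations}\label{hyp}
\begin{align}
|\ell_k(w,\chi)|&\le C_0(|\varphi|_{k,\eps}+f)|\chi|_{k,\eps}\qquad\text{for all }\chi\in\VV_N,\label{hyp1}\\
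\ell_k(w,\varphi)&\ge C_0^{-1}|\varphi|_{k,\eps}^2-C_0f^2 .\label{hyp2}
\end{align}
\end{subequations}
Then, at this time,
\begin{equation}\label{par}
\tfrac{\dd}{\dd t}E_k[w]+C_0^{-1}|\varphi|_{k,\eps}^2+\n w_{k+3}^2\lesssim_{k,C_0}\n w_0^2+g^2 .
\end{equation}
\end{proposition}

\begin{proof}
Since $\frac{\dd}{\dd t}E_k[w]=-2\ell_k(w,\varphi)+O(\n w_{k+2}^2)$, hypothesis \eqref{hyp2} gives
\begin{equation}\label{par1}
\tfrac{\dd}{\dd t}E_k[w]+2C_0^{-1}|\varphi|_{k,\eps}^2+\n w_{k+3}^2\lesssim\n w_{k+3}^2+g^2 .
\end{equation}
To absorb $\n w_{k+3}^2$, we use a test function concentrated near the free surface. Let $v:=\p^kw$ and $0<\sigma<1$, and put
\[
\chi:=\zeta(\eta)\PP_kv\in\VV_N,\qquad\zeta(\eta):=\big(1-\sigma^{-2}(1-\eta)\big)_+ .
\]
We have $\n{\zeta_\eta}_{L^2}=\sigma^{-1}$ and $\n\zeta_{L^2}\le\sigma$. Hardy's inequality and \eqref{Pj} give $|\PP_kv|_k\lesssim\n w_{k+2}$ and $|H(\PP_kv)'|_k\lesssim\n w_{k+3}$. Thus
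\[
|\chi|_{k,\eps}\lesssim\sigma^{-1}\n w_{k+2}+\sigma\n w_{k+3}.
\]
Next, $(\PP_kv)''=(\PP_{k+2}+4k+14)v''$ by \eqref{Pj}, so that
\[
-\ell_k(w,\chi)=\int_I\rho^{k+5}(av'')'v'''+(4k+14)E_k[w]\ge C_0^{-1}|\p^{k+3}w|_{k+3}^2-C\n w_{k+2}\n w_{k+3}.
\]
We combine this with \eqref{hyp1} and the interpolation inequality $\n w_{k+2}\le\sigma^2\n w_{k+3}+C_\sigma\n w_0$ to get
\[
\n w_{k+3}^2\lesssim\big(|\varphi|_{k,\eps}+\n w_{k+3}+g\big)\big(\sigma\n w_{k+3}+C_\sigma\n w_0\big).
\]
For small $\sigma$, Young's inequality gives $\n w_{k+3}^2\lesssim\sigma(|\varphi|_{k,\eps}^2+g^2)+C_\sigma'\n w_0^2$, with an implicit constant independent of $\sigma$. Inserting this into \eqref{par1} and choosing $\sigma$ small proves \eqref{par}.
\end{proof}

\section{Nonlinear theory}\label{sec:non}

\subsection{Main estimates}
We denote by $\FF^N_\eps(Y)$ the trace at $\eta=1$ of the solution $\phi$ to \eqref{weak} with $K=\KK_\eps(Y)$, and we write $\FF_\eps:=\FF_\eps^\infty$. By \S\ref{sec:trafo} and Proposition~\ref{prop:ell}(a), regular solutions of \eqref{hs} correspond exactly to solutions of
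\begin{equation}\label{evo}
Y_t=\FF_\eps(Y)
\end{equation}
with the stated regularity of $Y$. We also define
\[
\LL u:=\tfrac1{24}\p^4(Hu),\qquad\NN(u):=\tfrac1{24}\KK_0(x+u)-x-u+\LL u .
\]
The operator $\LL$ is symmetric for the weight $H$ and preserves degrees. Hence $\LL P_n=\binom{n+4}{4}P_n$, with eigenvalues $1,5,15,\dots$ (cf.~\cite{BW}), and $\n{\LL u}_k\sim\n u_{k+4}$. The following two propositions are proved in \S\ref{sec:struct}.

\begin{proposition}\label{prop:non}
Let $Y,\bar Y\in\OO_M$ be smooth and $\chi\in\VV_\infty$. Let $\ell_k$ be formed with the coefficient $a$ of $Y$.
\begin{enumerate}[(a)]
\item We have $\n{\KK_\eps(Y)}_k\lesssim\n Y_{k+4}$ and
\[
\int_I\rho^{k+2}\p^k\KK_\eps(Y)\,\chi_{|\eta=1}=\ell_k(Y,\chi)+O(\n Y_{k+3}|\chi_\eta|_k).
\]
\item If $\n Y_{k+12},\n{\bar Y}_{k+12}\le M$ and $d:=Y-\bar Y$, then $\n{\KK_\eps(Y)-\KK_\eps(\bar Y)}_k\lesssim\n d_{k+4}$ and
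\[
\int_I\rho^{k+2}\p^k\big(\KK_\eps(Y)-\KK_\eps(\bar Y)\big)\chi_{|\eta=1}=\ell_k(d,\chi)+O(\n d_{k+3}|\chi_\eta|_k).
\]
\item If $Y=x+u$ and $\n Y_{k+8}\le M$, then $\n{\NN(u)}_k\lesssim\n u_{k+8}\n u_{k+4}$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:exp}
Let $Y\in\OO_M$ be smooth with $\n Y_{k+12}\le M$. Then $\n{\FF_\eps(Y)-\KK_0(Y)}_k\lesssim\eps^2$. If also $\n Y_{k+16}\le M$, then $\n{\FF_\eps(Y)-\KK_0(Y)-\eps^2\mathcal G(Y)}_k\lesssim\eps^4$, where
\[
\mathcal G(Y):=\tfrac13(A\p+2\theta)A\p\,\KK_0(Y)-\tfrac12(J\p)^2\theta^3 .
\]
\end{proposition}

Propositions~\ref{prop:ell} and \ref{prop:non}(a) show that, for every $N\le\infty$, the function $\phi$ defining $\FF^N_\eps(Y)$ satisfies
\begin{equation}\label{phib}
\n{\FF_\eps^N(Y)}_k\le\n\phi_{k,\eps}\lesssim\n Y_{k+4},\qquad r_k\lesssim\n Y_{k+3}.
\end{equation}
In particular, a solution of $Y_t=\FF^N_\eps(Y)$ with values in $\OO_M$ obeys $\n{Y_t}_8\lesssim1$. Hence $|a_t|\lesssim1$, and by \eqref{coefb} the coefficient $a$ is admissible in Proposition~\ref{prop:par}.

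\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem~\ref{th1}]
\emph{Step 1: Uniform estimates.} For $N<\infty$, the map $\FF_\eps^N$ is a smooth vector field on $\{Y\in\mathbb P_N:\min Y'>0\}$, because the form in \eqref{weak} is coercive and depends smoothly on $Y$. Let $Y_N$ solve
\[
\p_tY_N=\FF^N_\eps(Y_N),\qquad Y_N(0)=\Pi_NY^{(0)} .
\]
For large $N$ we have $Y_N(0)\in\OO_{2M}$. Let $M'\ge8M$, to be fixed below, and consider a time interval starting at $0$ on which $Y_N\in\OO_{M'}$.

For $k\le N$ we test \eqref{weak} with $S_k\chi$, where $\chi\in\VV_{N-k}$. By \eqref{Sk} and Proposition~\ref{prop:non}(a),
\[
\ell_k(Y_N,\chi)=B_0(\phi,S_k\chi)+O(\n{Y_N}_{k+3}|\chi|_{k,\eps}).
\]
Lemma~\ref{lem:coer} and \eqref{phib} show that \eqref{hyp} holds on $\VV_{N-k}$ with $w=Y_N$, $\varphi=\p^k\phi$, and $g=0$. Therefore
\begin{equation}\label{apriori}
\tfrac{\dd}{\dd t}E_k[Y_N]+\n{Y_N}_{k+3}^2\lesssim_{k,M'}1 .
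\end{equation}
We also have $\n{Y_N(t)-Y_N(0)}_8\lesssim_{M'}t$. For $t$ small in terms of $M'$, it follows that $Y_N'\ge1/(4M)$, $a\sim_M1$, and $\n{Y_N}_0\lesssim_M1$. Then \eqref{apriori} with $k=10$ gives
\[
\n{Y_N(t)}_{12}^2\le C(M)\big(1+C(M')t\big).
\]
We choose $M'$ with $M'^2\ge8C(M)$ and then $T_0\le1$ small. By continuity, $Y_N$ exists and lies in $\OO_{M'}$ on $[0,2T_0]$.

For $k\ge10$, integration of \eqref{apriori} gives $\n{Y_N(t)}_{k+2}\lesssim\n{Y^{(0)}}_{k+2}$. By interpolation, $E_k^{1+1/(k+2)}\lesssim\n{Y_N}_{k+3}^2$. So \eqref{apriori} also implies $\frac{\dd}{\dd t}E_k+cE_k^{1+1/(k+2)}\le C$, and hence $E_k\lesssim t^{-k-2}$. These are the bounds in (a) for $Y_N$.

\medskip
\emph{Step 2: Existence.} By the Arzel\`a--Ascoli theorem and interpolation, a subsequence converges to a limit $Y$ in $C^0([0,2T_0];\HH^{11})$, and in $C^0([\tau,2T_0];\HH^k)$ for all $k$ and $\tau>0$. The limit inherits the bounds. By Proposition~\ref{prop:ell}(b) and dominated convergence,
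\[
Y(t)=Y(\tau)+\int_\tau^t\FF_\eps(Y)\,\dd t' ,
\]
and the integrand is continuous with values in $C^\infty(\bar I)$. So $Y$ is a regular solution satisfying (a), and $\phi\in C^\infty(\bar Q)$ by Proposition~\ref{prop:ell}(a).

\medskip
\emph{Step 3: Uniqueness and continuation.} Let $Y$ and $\bar Y$ be as in (c), and mark quantities belonging to $\bar Y$ by a bar. Put $d:=Y-\bar Y$ and $\varphi:=\phi-\bar\phi$. We have
\[
V-\bar V=(J^2-\bar J^2)H\p_x+(\theta-\bar\theta)(1-\eta\p_\eta),\qquad|J^2-\bar J^2|_0+|\theta-\bar\theta|_0\lesssim\n d_2 .
\]
By \eqref{phib} and Lemma~\ref{lem:norms}(b),
\[
\int_0^1\sup_x\big(\bar\phi^2+\bar\phi_\eta^2+(H\bar\phi_x)^2\big)\dd\eta\lesssim\n{\bar\phi_\eta}_5^2\lesssim1 .
\]
Consequently,
\[
(B_0-\bar B_0)(\bar\phi,\chi)=\eps^2\int_QH\big((V-\bar V)\bar\phi\;V\chi+\bar V\bar\phi\;(V-\bar V)\chi\big)=O(\n d_2|\chi|_{0,\eps}).
\]
Subtracting the two weak formulations and using Proposition~\ref{prop:non}(b) with $k=0$, we obtain
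\[
\ell_0(d,\chi)=B_0(\varphi,\chi)+O(\n d_3|\chi|_{0,\eps}).
\]
By \eqref{coer0}, Proposition~\ref{prop:par} applies with $w=d$, $k=0$, and $g=0$. Since $\frac{\dd}{\dd t}\n d_0^2\le2\n d_0|\varphi|_{0,\eps}$, we arrive at
\[
\tfrac{\dd}{\dd t}\big(E_0[d]+\n d_0^2\big)\lesssim\n d_0^2\qquad\text{for }t>0 .
\]
By interpolation, $d$ is continuous at $t=0$ in $\HH^2$. Gr\"onwall's lemma gives (c), and with it uniqueness. Statement (b) follows by applying (a) at initial times close to $T_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Choose $M$ with $\bar Y\in\OO_M$ on $[0,T]$. Let $[0,T_1]\subset[0,T]$ be an interval on which $Y$ exists and lies in $\OO_{2M}$. We apply Theorem~\ref{th1}(a) at varying initial times. This bounds $Y$ and $\bar Y$ in every $\HH^k$ on $[0,T_1]$, independently of $\eps$ and $T_1$. By Proposition~\ref{prop:exp}, the difference $d:=Y-\bar Y$ satisfies
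\begin{equation}\label{deq}
d_t=\KK_0(Y)-\KK_0(\bar Y)+O(\eps^2)\qquad\text{in every }\HH^k .
\end{equation}
Let $k\ge10$. Proposition~\ref{prop:non}(b), used with parameter $0$ and thus with $a=J^5$, gives
\[
\ell_k(d,\chi)=\int_I\rho^{k+2}(\p^kd_t)\chi_{|\eta=1}+O\big((\n d_{k+3}+\eps^2)|\chi_\eta|_k\big).
\]
Hence \eqref{hyp} holds for the norm $|\cdot|_{k,0}$ with $w=d$, $\varphi=\eta\,\p^kd_t$, and $g=\eps^2$. We also have $\n{d_t}_0\lesssim\n d_4+\eps^2$. Therefore
\[
\tfrac{\dd}{\dd t}\big(E_k[d]+\n d_0^2\big)\lesssim E_k[d]+\n d_0^2+\eps^4 ,
\]
and $\n d_{k+2}\lesssim\eps^2$ on $[0,T_1]$. For small $\eps$ this implies $Y\in\OO_{3M/2}$ on $[0,T_1]$. By continuity and Theorem~\ref{th1}(b), we can take $T_1=T$. The estimate in $C^m$ follows from Lemma~\ref{lem:norms}(b).

For optimality, take $Y^{(0)}=x$, so that $\bar Y=Lx$. Suppose that $d=o(\eps^2)$ in $C^4$, uniformly on $[0,T]$. Integrating \eqref{evo} and using the second part of Proposition~\ref{prop:exp}, we get $\int_0^T\mathcal G(Lx)\,\dd t=0$. This is impossible, because $\mathcal G(Lx)=L^{-8}\mathcal G(x)$ and
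\begin{equation}\label{Gx}
\mathcal G(x)=24HH'-\tfrac12(H'^3)''=24\big(4x-68x^3+156x^5-92x^7\big).\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th3}]
\emph{Step 1: Self-similar variables.} The test function $\chi=\eta$ satisfies $V\chi=0$. Hence \eqref{weak} gives
\[
\frac{\dd}{\dd t}\int_IHY=\int h\kappa_y\,\dd y=-\int\theta\theta_y(1+\eps^2\theta^2)^{-3/2}\,\dd y=0,
\]
since $\theta$ vanishes at both contact points. A translation by $-y_c$ does not increase $\n{Y^{(0)}-x}_k$, so we may assume $y_c=0$.

Under $Y\mapsto\lambda Y$, the operators $V$ and $\TT$ are multiplied by $\lambda^{-2}$, and $\KK_\eps(\lambda Y)=\lambda^{-4}\KK_{\eps/\lambda^2}(Y)$. Thus
\begin{equation}\label{scal}
\FF_\eps(\lambda Y)=\lambda^{-4}\FF_{\eps/\lambda^2}(Y)\qquad\text{for }\lambda\ge1 .
\end{equation}
Put $s:=\ln L$, $X:=Y/L=:x+u$, and $\eps_s:=\eps e^{-2s}$. Since $L^4\frac{\dd L}{\dd t}=24$, equation \eqref{evo} becomes
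\begin{equation}\label{ueq}
\p_su+\LL u=\NN(u)+\tfrac1{24}\big(\FF_{\eps_s}(X)-\KK_0(X)\big),\qquad\int_IHu=0 .
\end{equation}

\medskip
\emph{Step 2: Global existence.} Fix $M$ such that $\OO_M$ contains a ball around $x$ in $\HH^{12}$, and let $\delta_0\le1$ be smaller than its radius. Suppose that $\n{u(s)}_{12}\le\delta_0$ on $[0,s_1]$.

Let $s'\in[0,s_1]$ correspond to the time $t'$. By \eqref{scal}, the function $\tau\mapsto e^{-s'}Y(t'+e^{5s'}\tau)$ solves \eqref{evo} with parameter $\eps_{s'}\le1$ and initial datum $X(s')\in\OO_M$. At $\tau=(e^{5\sigma}-1)/120$ it equals $e^\sigma X(s'+\sigma)$. Put $\sigma_0:=\frac15\ln(1+120T_0)$. Theorem~\ref{th1}(a) shows that the solution exists up to $s_1+\sigma_0$, and that
\begin{equation}\label{high}
\n{X(s)}_{13}\lesssim1\quad\text{on }[0,s_1],\qquad\n{X(s)}_k\lesssim_k1\quad\text{on }[\sigma_0,s_1].
\end{equation}
Let $D:=\int_IHu\,\LL u\sim\n u_2^2$. Since $u$ is orthogonal to $P_0$, we have $\n{\LL u}_0^2\ge5D$. We test \eqref{ueq} with $H\LL u$ and use Propositions~\ref{prop:non}(c) and \ref{prop:exp}:
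\[
\tfrac12\tfrac{\dd}{\dd s}D+\n{\LL u}_0^2\le C\big(\delta_0\n{\LL u}_0+\eps_s^2\big)\n{\LL u}_0\le\tfrac1{10}\n{\LL u}_0^2+C'\eps^4e^{-8s},
\]
provided $\delta_0$ is small. Hence $\frac{\dd}{\dd s}D+9D\lesssim\eps^4e^{-8s}$, which gives \eqref{stab} on $[0,s_1]$. Interpolation with \eqref{high} yields $\n u_{12}\lesssim\delta^{1/11}$. For small $\delta$ we thus have $\n u_{12}\le\delta_0/2$ on $[0,s_1]$. By continuity, $s_1$ can be taken arbitrarily large.

\medskip
\emph{Step 3: Asymptotics.} Let $s\ge\sigma_0$, which includes all $t\ge1$. Interpolation between \eqref{stab} and \eqref{high} gives $\n u_k\lesssim_ke^{-3s}$ for every $k$. We have
\[
\LL x^n=\tbinom{n+4}4x^n-2\tbinom{n+2}4x^{n-2}+\tbinom n4x^{n-4}.
\]
The coefficients of $W=W_1x+W_3x^3+W_5x^5+W_7x^7$ solve
\begin{gather*}
326W_7=-92,\qquad122W_5-252W_7=156,\\
31W_3-70W_5+35W_7=-68,\qquad W_1-10W_3+5W_5=4 .
\end{gather*}
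By \eqref{Gx}, this means $(\LL-4)W=\frac1{24}\mathcal G(x)$.

The function $\tilde u:=u-\eps_s^2W$ is orthogonal to $P_0$. The expression $\mathcal G(X)$ is a smooth function of $x$ and of the first six derivatives of $X$, so $\n{\mathcal G(X)-\mathcal G(x)}_k\lesssim\n u_{k+12}$ by Lemma~\ref{lem:norms}. Equation \eqref{ueq} and Propositions~\ref{prop:non}(c) and \ref{prop:exp} now give
\[
\n{\p_s\tilde u+\LL\tilde u}_k\lesssim\n u_{k+12}^2+e^{-4s}\n u_{k+12}+e^{-8s}.
\]
The right-hand side is $O(e^{-6s})$. Duhamel's formula in the basis $(P_n)_{n\ge1}$ yields $\n{\tilde u}_k\lesssim e^{-5s}$, and so $\n u_k\lesssim e^{-4s}$ for every $k$. The right-hand side is therefore even $O(e^{-8s})$. The eigenvalue of $P_1$, which is a multiple of $x$, equals $5$, and all further eigenvalues are at least $15$. A second use of Duhamel's formula gives $\tilde u=ce^{-5s}x+O(e^{-8s})$ in every $\HH^k$. This is \eqref{asym}.
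\end{proof}

\subsection{Structure of the nonlinearity and proof of the main estimates}\label{sec:struct}
Applying $\p_y=J\p$ to $\theta$ and using $J'=-J^2Y''$, we find
\begin{equation}\label{h3}
\begin{aligned}
h_{yy}&=H''J^3-J^4(HY'''+3H'Y'')+3HJ^5Y''^2,\\
h_{yyy}&=H'''J^4-J^5(HY''''+4H'Y'''+6H''Y'')\\
&\quad+J^6(15H'Y''^2+10HY''Y''')-15HJ^7Y''^3 .
\end{aligned}
\end{equation}
The bracket multiplying $J^5$ in $h_{yyy}$ equals $24(\LL Y-4xY'-Y)$. Furthermore,
\[
\KK_\eps(Y)=(1+\eps^2\theta^2)^{-3/2}h_{yyy}-3\eps^2(1+\eps^2\theta^2)^{-5/2}\theta h_{yy}^2 .
\]
Consequently,
\begin{equation}\label{split}
\KK_\eps(Y)=-a\,\p^4(HY)+R(Y),
\end{equation}
where $R(Y)$ is a smooth function of $x$, $\eps^2$, and the quantities
\begin{equation}\label{list}
Y,\qquad Y',\qquad\rho Y'',\qquad\rho^2Y''',\qquad\rho Y''^2,\qquad\rho^2Y''Y'''.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:non}]
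We begin with the principal part in \eqref{split}. Let $w$ be smooth and $g:=\p^{k+2}w$. Leibniz' rule and $H''=2\rho'^2-4\rho$ give
\[
\p^{k+4}(Hw)=\rho^{-k-2}(\rho^{k+4}g)''+c_1\rho g+c_2x\p^{k+1}w+c_3\p^kw,
\]
with constants $c_i$ depending on $k$. The last three terms are bounded in $|\cdot|_k$ by $\n w_{k+2}$. For $\chi=\chi(x)$, integration by parts gives
\[
\int_Ia(\rho^{k+4}g)''\chi=\int_Ia\rho^{k+4}g\chi''-\int_I\big(2(a'\rho^{k+4}g)'-a''\rho^{k+4}g\big)\chi ,
\]
and the last integral is $O(\n w_{k+3}|\chi|_k)$ by \eqref{coefb}. The commutator $[\p^k,a]\p^4(Hw)$ is estimated by \eqref{comm}. Altogether, for $\chi\in\VV_\infty$,
\begin{equation}\label{princ}
\begin{aligned}
&-\int_I\rho^{k+2}\p^k\big(a\,\p^4(Hw)\big)\chi_{|\eta=1}\\
&\qquad=\ell_k(w,\chi)+O\Big(\big(\n w_{k+3}+\n Y_{k+3}\n w_{\min\{k+3,8\}}\big)|\chi_\eta|_k\Big).
\end{aligned}
\end{equation}

\emph{Part (a).} Put $m:=\rho Y''$, so that $\n{Y'}_{k+1}+\n m_{k+1}\lesssim\n Y_{k+3}$. We have
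\[
\rho^2Y'''=\rho m'+2xm,\qquad\rho^2Y''Y'''=\rho\,(Y')'m'+2x\rho\,(Y')'(Y')' .
\]
By Lemma~\ref{lem:norms}(b) and (c), all quantities in \eqref{list} are bounded in $\HH^k$ by $\n Y_{k+3}$, and they are bounded pointwise. Lemma~\ref{lem:norms}(d) gives $\n{R(Y)}_k\lesssim\n Y_{k+3}$. Lemma~\ref{lem:norms}(c) gives $\n{a\,\p^4(HY)}_k\lesssim\n Y_{k+4}$. Together with \eqref{princ} for $w=Y$, this proves (a).

\medskip
\emph{Part (b).} We apply the mean value theorem to $a$ and $R$ along the segment from $\bar Y$ to $Y$, which lies in $\OO_M$. In view of \eqref{split} and \eqref{list},
\[
\KK_\eps(Y)-\KK_\eps(\bar Y)=-a\,\p^4(Hd)+b_0d+b_1d'+b_2\,\rho d''+b_3\,\rho^2d''' .
\]
The $b_i$ are smooth functions of $x$, $\eps^2$, and the derivatives of $Y$ and $\bar Y$ of order at most four. By Lemma~\ref{lem:norms}(b) and (d), they and $a$ are bounded in $\HH^{k+4}$. By Lemma~\ref{lem:norms}(c), they are then bounded multipliers on $\HH^k$. So the last four terms are $O(\n d_{k+3})$ in $\HH^k$, and the first is $O(\n d_{k+4})$. Now \eqref{princ} for $w=d$ proves (b).

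\medskip
\emph{Part (c).} Insert $Y=x+u$ and $H'''=24x$ into \eqref{h3}. The constant and linear terms of $h_{yyy}$ are $24(x+u-\LL u)$. Hence $\NN(u)$ is a finite sum of products $F(x,u',u'')\,q$, where $F$ is smooth with $F(x,0,0)=0$ and
\[
q\in\{u',\ u'',\ \rho u''',\ \rho^2u''''\}.
\]
Lemma~\ref{lem:norms}(b) and (d) give $\n q_k\lesssim\n u_{k+4}$ and $\n{F(x,u',u'')}_{k+4}\lesssim\n u_{k+8}$. The claim follows from Lemma~\ref{lem:norms}(c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exp}]
By \eqref{coefb} and Lemma~\ref{lem:norms}, we have $\n{\TT V\chi}_k\lesssim\n{\chi_\eta}_{k+2}$ for $\chi\in\VV_\infty$. The expression $\KK_\eps(Y)$ is a smooth function of $x$, $\eps^2$, and $Y',\dots,Y''''$. Taylor's formula in $\eps^2$ therefore gives
\[
\KK_\eps(Y)=\KK_0(Y)-\tfrac{\eps^2}2(J\p)^2\theta^3+O(\eps^4)\qquad\text{in }\HH^k .
\]
With \eqref{ell} and \eqref{phib} we obtain $\n{\phi_\eta-\KK_0(Y)}_k\lesssim\eps^2$. Integration over $\eta\in(0,1)$ proves the first claim.

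Under the stronger assumption, this estimate also holds at order $k+2$. Inserting it into \eqref{ell} gives
\[
\phi_\eta=\KK_\eps(Y)-\eps^2\,\TT V\big(\eta\KK_0(Y)\big)+O(\eps^4)\qquad\text{in }\n\cdot_k .
\]
With $G:=A\p\KK_0(Y)$ we have $V(\eta\KK_0(Y))=\eta G$ and
\[
\int_0^1\TT(\eta G)\,\dd\eta=-\tfrac13\theta G-\tfrac13(AG'+\theta G)=-\tfrac13(A\p+2\theta)G .
\]
Integration over $\eta\in(0,1)$ proves the second claim.
\end{proof}

\end{document}
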